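# A selection principle for transport by the three-dimensional Navier-Stokes equations with space-time white noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** The local solution $u$ of the three-dimensional Navier-Stokes equations with space-time white noise is only a distribution, so the transport equation with velocity $u$ has no classical meaning. We prove that vanishing diffusivity, mollification of $u$, and every combination of the two select one and the same solution. The convergence holds in probability, at a polynomial rate. The limit is a flow of Markov kernels determined by $u$, and these kernels have no atoms. The proof rests on a paracontrolled change of variables which turns the equation into a small perturbation of Kraichnan's model.

**2020 Mathematics Subject Classification:** 60H17, 35Q49, 76F25

**Keywords:** stochastic Navier-Stokes equation, transport equation, selection principle, paracontrolled distribution, flow of kernels

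## 1 Introduction

We study the transport of a passive scalar $\theta$ on $\mathbb T^3=(\mathbb R/2\pi\mathbb Z)^3$,
$$\partial_t\theta+u\cdot\nabla\theta=0,\tag{1.1}$$
when the velocity solves
$$\partial_tu+\lambda\,\mathrm{div}(u\otimes u)+\nabla\pi=\Delta u+\xi,\qquad \mathrm{div}\,u=0,\qquad u(0)=u_0.\tag{1.2}$$
Here $\xi$ is space-time white noise with its spatial mean removed, and $\lambda\in\mathbb R$. The Navier-Stokes (N-S) equation is the case $\lambda=1$.

Zhu and Zhu [ZZ15] solved (1.2) up to an explosion time $\tau$, using regularity structures [Hai14] and paracontrolled distributions [GIP15]. Global non-unique solutions were later obtained by convex integration [HZZ23]. The velocity has regularity just below $-1/2$, far outside the theory of DiPerna and Lions [DL89].

The natural way to interpret (1.1) is to regularise it. Take a Schwartz function $\rho\ge0$ with integral one, put $u_\delta=\delta^{-3}\rho(\cdot/\delta)*u$ and $u_{\delta}=u$ for $\delta=0$, and consider
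$$\partial_t\theta+u_\delta\cdot\nabla\theta=\kappa\Delta\theta,\qquad(\kappa,\delta)\in[0,1]^2\setminus\{(0,0)\}.\tag{1.3}$$
We write $S^{\kappa,\delta}_{s,t}$ for its solution operator on $L^2$. The *selection problem* asks whether $S^{\kappa,\delta}$ has a limit that does not depend on how $(\kappa,\delta)$ tends to zero.

For deterministic rough velocities the answer can be negative, even for bounded ones. This holds for smooth approximation [CCS20, DG22] and for vanishing diffusivity [CoCS23, HT25]. For Gaussian velocities that are white in time, that is, for Kraichnan's model, Le Jan and Raimond [LR02] constructed a canonical solution. It is in general a flow of Markov kernels rather than of maps, as predicted in [BGK98]. Finer properties were proved in [Row23, GGM26, DGP25]. These arguments use the independence of the velocity at different times.

Velocities with time correlations are much less understood. A phase diagram for Gaussian ones was proposed in [CGHKV03] and is studied numerically in [MM26]. Recent rigorous work concerns uniqueness of trajectories in random Hölder fields [CHR26] and anomalous regularisation in frozen random fields [ABK26]. For stochastic N-S velocities, [BBP18] treats spatially regular noise, where trajectories are classical. In [HPZZ23] total dissipation is obtained with a specially designed forcing and friction that blow up at the final time. To our knowledge, selection has not been proved for a solution of a fluid equation in a regime where the limiting trajectories split.

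We prove it here for (1.2). The heuristic picture is as follows. The Gaussian part $X$ of $u$ has size $K^{1/2}$ and correlation time $K^{-2}$ at frequency $K$. It should therefore act like a Kraichnan velocity of Hölder exponent $1/2$. Relative to such a velocity, a drift is of lower order if it has positive Hölder regularity. Two terms just miss this threshold: the second term $Y$ in the expansion of $u$, and the interaction of $X$ with its own corrector $(-\Delta)^{-1}X$. Moreover, every corrector is again transported by the distribution $u$, so no finite expansion closes.

The way out is the idea used for (1.2) in [ZZ15]. One separates a few explicit Gaussian polynomials, whose divergent constants drop out, and then makes a paracontrolled ansatz. We apply this ansatz to the *coordinates*. The result is a random diffeomorphism $\Phi_t$ with $\nabla\Phi_t$ close to the identity, in which particles solve an Itô equation with Hölder drift and nearly Kraichnan noise. For such equations we prove a stability estimate in a negative Sobolev space.

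Several ingredients are borrowed. Changes of variables that remove a drift go back to Zvonkin [Zvo74]. Correctors for fast velocities go back to [PSV77] and were used for fluids in [DP22, HPZZ23]. The coercivity of Kraichnan noise in negative Sobolev spaces is due to [CM23, GGM26].

**Theorem 1.1** Let $u_0\in\mathcal C^{-z}$, $1/2<z<3/4$, be divergence free with mean zero, and let $u$ be the maximal solution of (1.2) on $[0,\tau)$. For every $s>0$ there are random contractions $S_{s,t}$ of $L^2(\mathbb T^3)$, $s\le t<\tau$, independent of $\rho$, with the following properties.

(i) For every $\theta\in L^2$ and $T>s$, with $c=10^{-5}$,
$$(\kappa+\delta)^{-c}\,1_{\{T<\tau\}}\sup_{t\in[s,T]}\|S^{\kappa,\delta}_{s,t}\theta-S_{s,t}\theta\|_{H^{-1}}\longrightarrow0$$
in probability as $(\kappa,\delta)\to(0,0)$.

(ii) There are random Markov kernels $p_{s,t}$ preserving Lebesgue measure such that $S_{s,t}^*g(x)=\int g(y)p_{s,t}(x,dy)$. For $0<r\le s\le t$ we have $S_{s,t}S_{r,s}=S_{r,t}$ almost surely on $\{t<\tau\}$. For $\delta>0$ let
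$$dZ=u_\delta(t,Z)dt+\sqrt{2\kappa}\,dB,$$
where $B$ is an independent Brownian motion and $Z_s$ is independent with a fixed density in $L^2$. Conditionally on $u$, the finite-dimensional distributions of $Z$ before $\tau$ converge in probability to those of the Markov process with kernels $p$.

(iii) Almost surely, $p_{s,t}(x,\cdot)$ has no atoms for almost every $(t,x)\in(s,\tau)\times\mathbb T^3$.

**Remark 1.2** i) Both $\delta=0$ and $\kappa=0$ are allowed. Thus the classical flows of the smooth fields $u_\delta$ converge to a process that is still random when $u$ is given. It is the same process that vanishing molecular noise selects.

ii) For $\lambda=0$ we have $\tau=\infty$, and the theorem is a global result for a Gaussian velocity with time correlations.

iii) We make no claim after the explosion time or for $s=0$. The exponent $c$ is not optimised.

Section 2 constructs the change of variables and compares two approximations. Section 3 proves Theorem 1.1. A covariance computation is left to the appendix.

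## 2 The transport equation in paracontrolled coordinates

### 2.1 Preliminaries

We write $\|\cdot\|$ for the $L^2$ norm and $\langle k\rangle=(1+|k|^2)^{1/2}$. The Leray projection is $P$, with symbol $\hat P$. The letters $K,L$ denote elements of $\{1,2,4,\dots\}$, and $\Pi_K$ is the Fourier projection onto $K\le|k|<2K$. We put $F_{<K}=\sum_{L<K}F_L$ and $F_{\le K}=F_{<2K}$. For $v\in\mathbb R^3\otimes\ell^2$ we write $v^{\otimes2}=\sum_jv_j\otimes v_j$. For nearby points, $x-y$ is the shortest representative.

Two standard facts will be used repeatedly, also for functions with values in a Hilbert space. If $F$ has spectrum in a ball of radius $CK$, then $\|\nabla F\|_\infty\lesssim K\|F\|_\infty$ (Bernstein's inequality). If each $F_K$ has such a spectrum and $\|F_K\|_\infty\le K^{-\gamma}$ with $0<\gamma<1$, then $\|\sum_KF_K\|_{\mathcal C^\gamma}\lesssim1$.

Let $W$ be the cylindrical Wiener process with $\partial_tW=P\xi$, extended to negative times, and let $(\mathcal F_t)$ be its usual filtration. We identify $W$ with its coordinates in a real orthonormal basis of divergence-free, mean-zero eigenfunctions of $\Delta$. Set
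$$X(t)=\int_{-\infty}^te^{(t-r)\Delta}dW_r,\qquad Y(t)=-\lambda\int_{-\infty}^te^{(t-r)\Delta}P\,\mathrm{div}(X\otimes X)(r)\,dr.$$
The field $Y$ is defined mode by mode in the second Wiener chaos. The only result we need about (1.2) is the following.

**Theorem 2.1** ([ZZ15, Section 3.2 and Theorem 3.12]) There are a stopping time $\tau>0$ and an adapted maximal solution $u\in C([0,\tau);\mathcal C^{-z})$. Moreover $X+Y\in C([0,\infty);H^{-1})$, and
$$w:=u-X-Y\in C((0,\tau);\mathcal C^{1/5}).$$

In the notation of [ZZ15], with $\delta_0=1/4$, we have $X=u_1$ and $w=u_3+u_4-e^{t\Delta}Y(0)$. The coefficient of the nonlinearity is written as $1/2$ there, and its value plays no role.

For $\delta>0$ equation (1.3) is classical. For $\delta=0$ and $\kappa>0$, the matrix $\Psi_{ij}=\Delta^{-1}(\partial_ju_i-\partial_iu_j)$ is continuous and antisymmetric, and $u\cdot\nabla\theta=\sum_{i,j}\partial_j(\Psi_{ij}\partial_i\theta)$. Hence (1.3) is uniformly parabolic in divergence form and has a unique solution in $C_tL^2\cap L^2_tH^1$. The mollified matrices converge uniformly to $\Psi$. The energy estimate for the difference of solutions therefore gives, for $T<\tau$ and $\kappa>0$,
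$$S^{\kappa,\delta}_{s,\cdot}\theta\to S^{\kappa,0}_{s,\cdot}\theta\quad\text{in }C([s,T];L^2)\text{ as }\delta\to0.\tag{2.1}$$

Fix $0<s<T$. All constants may depend on $T$ and $\lambda$.

**Definition 2.2** A *scheme* is a triple $(\kappa,m,h)$, where

- $\kappa\in[0,1]$;
- $m:\mathbb Z^3\to\mathbb C$ is finitely supported, with $|m|\le1$ and $m(-k)=\overline{m(k)}$;
- $h$ is a progressively measurable divergence-free field on $[s,T]$, bounded together with each of its spatial derivatives.

Its velocity is $U=m(D)(X+Y)+h$ and its equation is $\partial_t\theta+U\cdot\nabla\theta=\kappa\Delta\theta$. Two schemes are *$(A,\varepsilon)$-close* if, for $i=1,2$ and at all times,
$$\kappa_i\le\varepsilon,\quad m_i(k)=1\text{ for }|k|<1/\varepsilon,\quad\|h_i\|_{\mathcal C^{1/5}}\le A,\quad\|h_1-h_2\|_\infty\le A\varepsilon.$$

For a given scheme put
$$X_K=m(D)\Pi_KX,\quad Y_K=m(D)\Pi_KY,\quad v_K=X_K+Y_K,\quad\psi_K=(-\Delta)^{-1}X_K.$$
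Then
$$d\psi_K=-X_Kdt+V_KdW,$$
where $V_K:\mathbb T^3\to\mathbb R^3\otimes\ell^2$ is deterministic, has spectrum in $|k|<2K$, and satisfies $\|V_K\|_\infty\lesssim K^{-1/2}$. Different $V_K$ involve disjoint sets of coordinates of $W$.

The next lemma, proved in the appendix, identifies the Kraichnan covariance.

**Lemma 2.3** There is $c_0>0$ such that the Lipschitz function
$$Q(r)=c_0|r|\Big(\tfrac32I-\tfrac12\,\frac{r\otimes r}{|r|^2}\Big)$$
has the following property. If $m=1$ on $|k|<N$ and $V=\sum_{K\ge K_0}V_K$, then for $|r|\le1$
$$\big|(V(x+r)-V(x))^{\otimes2}-2Q(r)\big|\lesssim K_0|r|^2+|r|^{3/2}+N^{-1}.$$

### 2.2 Paracontrolled ansatz

We collect the borderline terms in $f_K$ and introduce a second corrector $\eta_K$:
$$f_K=Y_K+X_{\le K}\cdot\nabla\psi_K-\psi_K\cdot\nabla X_{<K},\qquad\eta_K(t)=-\int_0^te^{-K^{3/2}(t-r)}f_K(r)\,dr.$$
Put $\zeta_K=\psi_K+\eta_K$. Its spectrum lies in $|k|<4K$. Define
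$$\Gamma(t)=\sup_K\Big(K^{-0.51}\|X_K\|_\infty+K^{-0.01}\|Y_K\|_\infty+K^{1.49}\|\psi_K\|_\infty+K^{1.74}\|\eta_K\|_\infty\Big)(t).$$
This process is adapted and continuous. The following bound is proved in Section 2.5.

**Lemma 2.4** $E\sup_{t\le T}\Gamma(t)\le C$, with $C$ independent of the scheme.

Starting from $\Phi_{K_0}(x)=x$, define
$$\Phi_{2K}=\Phi_K+\zeta_K\cdot\nabla\Phi_K,\qquad K\ge K_0.\tag{2.2}$$
Since $m$ is finitely supported, the sequence is eventually constant, and we call its final value $\Phi$. Thus $\Phi=\mathrm{id}+\sum_K\zeta_K\cdot\nabla\Phi_K$, which is a paracontrolled ansatz with $\nabla\Phi$ as the low-frequency factor.

**Proposition 2.5** There is an absolute constant $C_0$ with the following property. Given $A\ge1$ and $\nu\in(0,1/2)$, there are $K_0,B\ge1$ and $r_0\in(0,1)$ such that, for every scheme with $\|h\|_{\mathcal C^{1/5}}\le A$,
$$d\Phi+U\cdot\nabla\Phi\,dt=b\,dt+\Sigma\,dW\tag{2.3}$$
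for adapted fields $b,\Sigma$. Whenever $\Gamma(t)\le A$, the following hold.

(a) $\|\nabla\Phi-I\|_\infty\le\nu$, $\ \|b\|_{\mathcal C^{1/5}}\le B$ and $\|\Sigma\|_{\mathcal C^{1/2}}\le C_0$.

(b) If $m=1$ on $|k|<N$, then for $|x-y|\le r_0$
$$\big|(\Sigma(x)-\Sigma(y))^{\otimes2}-2Q(\Phi(x)-\Phi(y))\big|\le\nu|x-y|+C_0/N.$$

(c) If $m=0$ on $|k|\ge N$, where $N\ge1$, then $\|\nabla^2\Phi\|_\infty\le BN^{0.51}$.

(d) If two schemes are $(A,\varepsilon)$-close with $\varepsilon\le1/K_0$, and both satisfy $\Gamma(t)\le A$, then
$$\|\Phi^1-\Phi^2\|_\infty+\|b^1-b^2\|_\infty+\|\Sigma^1-\Sigma^2\|_\infty\le B\varepsilon^{1/5}.$$

*Proof* **The recursion.** Write $d\Phi_K=\dot\Phi_Kdt+\Sigma_KdW$ and put $b_K=\dot\Phi_K+v_{<K}\cdot\nabla\Phi_K$. Then $\Sigma_{K_0}=0$ and $b_{K_0}=v_{<K_0}$. The martingale parts of $\zeta_K$ and $\Phi_K$ are driven by disjoint coordinates of $W$, so their cross variation vanishes. Itô's product rule in (2.2) gives
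$$\Sigma_{2K}-\Sigma_K=V_K\cdot\nabla\Phi_K+\zeta_K\cdot\nabla\Sigma_K,\tag{2.4}$$
$$\dot\Phi_{2K}-\dot\Phi_K=\dot\zeta_K\cdot\nabla\Phi_K+\zeta_K\cdot\nabla\dot\Phi_K,$$
where $\dot\zeta_K=-X_K-K^{3/2}\eta_K-f_K$ is the drift of $\zeta_K$.

Insert $\dot\Phi_K=b_K-v_{<K}\cdot\nabla\Phi_K$ in the last term. The two terms containing $v_{<K}\otimes\zeta_K:\nabla^2\Phi_K$ cancel, and we find
$$b_{2K}-b_K=\zeta_K\cdot\nabla b_K+d_K\cdot\nabla\Phi_K+v_K\otimes\zeta_K:\nabla^2\Phi_K,\tag{2.5}$$
with $d_K=\dot\zeta_K+v_K+v_{\le K}\cdot\nabla\zeta_K-\zeta_K\cdot\nabla v_{<K}$. By the definition of $f_K$,
$$d_K=-K^{3/2}\eta_K+Y_{\le K}\cdot\nabla\psi_K-\psi_K\cdot\nabla Y_{<K}+v_{\le K}\cdot\nabla\eta_K-\eta_K\cdot\nabla v_{<K}.$$
Hence $\|d_K\|_\infty\lesssim A^2K^{-0.23}$ when $\Gamma\le A$. Equation (2.3) holds with $\Sigma=\lim\Sigma_K$ and $b=\lim b_K+h\cdot\nabla\Phi$. By induction, $\Phi_K-\mathrm{id}$, $\Sigma_K$ and $b_K$ have spectrum in $|k|\le5K$.

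**Estimate of $\Phi$.** By Bernstein's inequality,
$$\|\nabla\Phi_{2K}-\nabla\Phi_K\|_\infty\lesssim AK^{-0.49}\|\nabla\Phi_K\|_\infty.$$
Take $K_0$ so large that $\nu_0:=AK_0^{-0.49}$ is small. Then
$$\|\nabla\Phi_K-I\|_\infty\lesssim\nu_0,\qquad\|\nabla\Phi\|_{\mathcal C^{1/5}}\lesssim A,\qquad\|\nabla^2\Phi_K\|_\infty\lesssim AK^{0.51}.$$
This gives (c) and the first bound in (a).

**Estimate of $\Sigma$.** Suppose $\|\nabla\Sigma_K\|_\infty\le C_1K^{1/2}$. Then (2.4) is bounded by $C(1+C_1\nu_0)K^{-1/2}$, and so
$$\|\nabla\Sigma_{2K}\|_\infty\le\big(C_1+C'(1+C_1\nu_0)\big)K^{1/2}.$$
Choose $C_1=6C'$ and $\nu_0\le1/C_1$. The right hand side is then at most $C_1(2K)^{1/2}$, so the bound holds for all $K$. Returning to (2.4), we obtain
$$\|\Sigma_{2K}-\Sigma_K-V_K\|_\infty\lesssim\nu_0K^{-1/2}.$$
Therefore $\|\Sigma-V\|_{\mathcal C^{1/2}}\lesssim\nu_0$, while $\|V\|_{\mathcal C^{1/2}}\lesssim1$. This gives the bound on $\Sigma$ in (a). Since $Q$ is Lipschitz, Lemma 2.3 bounds the left hand side of (b) by a constant times
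$$\nu_0|x-y|+K_0|x-y|^2+|x-y|^{3/2}+N^{-1}.$$
Choosing first $K_0$ and then $r_0$ proves (b).

**Estimate of $b$.** By (2.5),
$$\|b_{2K}-b_K\|_\infty\lesssim AK^{-0.49}\|b_K\|_\infty+A^2K^{-0.23}+A^3K^{-0.47}.$$
So $b_K$ is bounded and $\|b_{2K}-b_K\|_\infty\le C(A,K_0)K^{-0.23}$. This completes (a).

Finally, for two close schemes the fields $\Phi_K,\Sigma_K,b_K$ coincide when $K_0\le K\le1/\varepsilon$. Summing the bounds on the remaining increments, and using $\|h_1-h_2\|_\infty\le A\varepsilon$, gives (d). $\square$

By (a), $\Phi_t$ is a diffeomorphism of $\mathbb T^3$, and both it and its inverse have Lipschitz constant at most $2$.

### 2.3 An estimate in a negative Sobolev space

Put $\beta=1/40$ and $\alpha=1/2+\beta$. Let $q$ be the convolution with itself of a nonzero, nonnegative, smooth radial function supported in $|r|\le1/2$. Then $q\ge0$, $\hat q\ge0$ and $\hat q(0)>0$, where $\hat q$ is the Fourier transform on $\mathbb R^3$. For $0<\ell_1<1/2$ define the smooth function
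$$\varphi(r)=\int_{\ell_1}^1\ell^{2\beta-2}q(r/\ell)\frac{d\ell}\ell,$$
regarded as a function on $\mathbb T^3$. It satisfies $\|\varphi\|_{C^3}\lesssim\ell_1^{-5}$.

Its Fourier transform is $\int_{\ell_1}^1\ell^{2\alpha}\hat q(\ell k)\,d\ell/\ell\ge0$. The same integral over $(0,1)$ is comparable to $\langle k\rangle^{-2\alpha}$. Hence
$$0\le\langle\mu,\varphi*\mu\rangle\lesssim\|\mu\|_{H^{-\alpha}}^2\lesssim\langle\mu,\varphi*\mu\rangle+\ell_1\|\mu\|^2.\tag{2.6}$$

**Lemma 2.6** The following holds for all $\nu$ below an absolute constant. Let $\|\tilde b\|_{\mathcal C^{1/5}}\le2B$ and $\|\tilde\Sigma\|_{\mathcal C^{1/2}}\le2C_0$. Put $a(x,y)=(\tilde\Sigma(x)-\tilde\Sigma(y))^{\otimes2}$, and suppose that, for some $r_1\in(0,1)$,
$$|a(x,y)-2Q(x-y)|\le3\nu\ell\qquad\text{whenever }|x-y|\le\ell,\quad\ell_1\le\ell\le r_1.\tag{2.7}$$
Define
$$\mathcal K(x,y)=\nabla\varphi(x-y)\cdot(\tilde b(x)-\tilde b(y))+\tfrac12\nabla^2\varphi(x-y):a(x,y).$$
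Then for all $\mu\in L^2$
$$\iint\mu(x)\mu(y)\mathcal K(x,y)\,dxdy\le C\big(\|\mu\|^2_{H^{-\alpha}}+\ell_1^{2\beta}\|\mu\|^2\big),$$
where $C$ depends only on $B,r_1,\nu$.

*Proof* Decreasing $r_1$, we may assume $Br_1^{1/5}\le\nu$. Let $\mathcal L=Q:\nabla^2$. Then
$$\mathcal K(x,y)=\mathcal L\varphi(x-y)+\int_{\ell_1}^1\ell^{2\beta}E_\ell(x,y)\frac{d\ell}\ell,$$
where
$$E_\ell=\ell^{-3}(\nabla q)\Big(\frac{x-y}\ell\Big)\cdot(\tilde b(x)-\tilde b(y))+\frac{\ell^{-4}}2(\nabla^2q)\Big(\frac{x-y}\ell\Big):\big(a(x,y)-2Q(x-y)\big).$$

**The main term.** The function $\mathcal Lq$ is radial, compactly supported and in $W^{2,1}$, so $\widehat{\mathcal Lq}(k)=O(\langle k\rangle^{-2})$. By scaling, for $k\ne0$,
$$\widehat{\mathcal L\varphi}(k)=\int_{\ell_1}^1\ell^{2\beta}\widehat{\mathcal Lq}(\ell k)\frac{d\ell}\ell=c_*|k|^{-2\beta}+O(|k|^{-2})+O(\ell_1^{2\beta}).$$
Here $c_*|k|^{-2\beta}$ is the same integral over $(0,\infty)$. It is the Fourier transform of $\mathcal L$ applied to
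$$\int_0^\infty\ell^{2\beta-2}q(r/\ell)\frac{d\ell}\ell=c_q|r|^{2\beta-2},\qquad c_q>0.$$
On radial functions $\mathcal Lf=c_0(|r|f''+3f')$. Therefore
$$\mathcal L|r|^{2\beta-2}=-2\beta(2-2\beta)c_0|r|^{2\beta-3}.$$
The Riesz kernel $|r|^{2\beta-3}$ has a positive Fourier transform, so $c_*<0$. Thus, with an absolute constant $c_1>0$,
$$\langle\mu,\mathcal L\varphi*\mu\rangle\le-c_1\|\mu\|^2_{H^{-\beta}}+C\|\mu\|^2_{H^{-1}}+C\ell_1^{2\beta}\|\mu\|^2.\tag{2.8}$$

**The error terms.** The kernel $E_\ell$ is symmetric and supported in $|x-y|\le\ell$. Let $\ell_1\le\ell\le r_1$. By (2.7) we have $|E_\ell|\lesssim\nu\ell^{-3}$. For $|x-y|\le2\ell$ and $|x'-x|\le\ell$, the bound on $\tilde\Sigma$ gives
$$|a(x,y)|\lesssim\ell,\qquad|a(x',y)-a(x,y)|\lesssim\ell^{1/2}|x'-x|^{1/2}.$$
Together with the bound on $\tilde b$, this yields
$$|E_\ell(x',y)-E_\ell(x,y)|\lesssim\ell^{-3}(|x'-x|/\ell)^{1/5}.$$
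Take the geometric mean of this bound and the bound on $|E_\ell|$, and apply Schur's test. For the integral operator with kernel $E_\ell$ we get
$$\|E_\ell\mu\|\lesssim\nu\|\mu\|,\qquad\|(E_\ell\mu)(\cdot+y)-E_\ell\mu\|\lesssim\nu^{1/2}(|y|/\ell)^{1/10}\|\mu\|\quad(|y|\le\ell).$$

By Plancherel's theorem, $\|\Pi_Kg\|\lesssim\sup_{|y|\le1/K}\|g(\cdot+y)-g\|$. Put $\mu_K=\Pi_K\mu$, adding the zero mode to $\mu_1$. Using the symmetry of $E_\ell$,
$$|\langle E_\ell\mu_K,\mu_L\rangle|\lesssim\nu^{1/2}\min\big\{1,(\ell\max(K,L))^{-1/10}\big\}\|\mu_K\|\|\mu_L\|.\tag{2.9}$$
Since $2\beta<1/10$, the scales $\ell\le r_1$ contribute at most
$$C\nu^{1/2}\sum_{K,L}\max(K,L)^{-2\beta}\|\mu_K\|\|\mu_L\|\le C'\nu^{1/2}\|\mu\|^2_{H^{-\beta}},$$
where $C'$ is absolute. We take $\nu$ so small that $C'\nu^{1/2}\le c_1/2$.

For $\ell\ge r_1$, the same argument gives (2.9) with $\nu^{1/2}$ replaced by a constant depending on $B$. These scales contribute at most $C(B,r_1)\|\mu\|^2_{H^{-1/20}}$. Because $\beta<1/20<\alpha$, interpolation bounds this by
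$$\tfrac{c_1}2\|\mu\|^2_{H^{-\beta}}+C\|\mu\|^2_{H^{-\alpha}}.$$
Adding (2.8) finishes the proof. $\square$

### 2.4 Comparison of two schemes

**Proposition 2.7** For each $A\ge1$ there are $C_A,\varepsilon_A>0$ with the following property. Let $\theta^1,\theta^2$ solve the equations of two $(A,\varepsilon)$-close schemes, with $\varepsilon\le\varepsilon_A$ and $\mathcal F_s$-measurable data satisfying $\|\theta^i_s\|\le1$. Then for all $\gamma>0$
$$\mathbb P\Big(\sup_{[s,T]}\|\theta^1-\theta^2\|^2_{H^{-1}}>\gamma\Big)\le\frac CA+\frac{C_A}\gamma\Big(E\|\theta^1_s-\theta^2_s\|_{H^{-1}}+\varepsilon^{1/1000}\Big),$$
where $C$ does not depend on $A$.

*Proof* Fix $\nu$ as in Lemma 2.6, and let $\Phi^i,b^i,\Sigma^i$ be given by Proposition 2.5. Let $\sigma$ be the first time after $s$ at which $\Gamma\ge A$ for one of the two schemes. By Lemma 2.4, $\mathbb P(\sigma\le T)\le C/A$. We work on $\{\sigma>s\}$ and at times $t\le\sigma\wedge T$. Constants may now depend on $A$.

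Take $\ell_1=\varepsilon^{1/50}$ and put
$$F=\sum_{i,j=1}^2(-1)^{i+j}\iint\theta^i(x)\theta^j(y)\,\varphi(\Phi^i(x)-\Phi^j(y))\,dxdy.$$
This is the quadratic form of $\varphi$ evaluated at the difference of the push-forwards $\Phi^1_\#\theta^1-\Phi^2_\#\theta^2$. In particular $F\ge0$.

Let $\mu=\Phi^1_\#(\theta^1-\theta^2)$. Since $\Phi^1$ is bi-Lipschitz and $\|\theta^i\|\le1$, we have $\|\mu\|\lesssim1$ and $\|\mu\|_{H^{-1}}\simeq\|\theta^1-\theta^2\|_{H^{-1}}$. By Proposition 2.5(d),
$$F=\langle\mu,\varphi*\mu\rangle+O(\ell_1^{-5}\varepsilon^{1/5}),\qquad\ell_1^{-5}\varepsilon^{1/5}=\varepsilon^{1/10}.\tag{2.10}$$

The velocities and the maps $\Phi^i$ are smooth in space. We may therefore apply Itô's formula to $F$, first for smooth data and then by density. After integration by parts, the transport terms combine with $d\Phi^i$ as in (2.3). The drift of the $(i,j)$ term is the integral of $\theta^i(x)\theta^j(y)$ against
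$$\nabla\varphi(\Phi^i(x)-\Phi^j(y))\cdot(b^i(x)-b^j(y))+\tfrac12\nabla^2\varphi(\Phi^i(x)-\Phi^j(y)):(\Sigma^i(x)-\Sigma^j(y))^{\otimes2},\tag{2.11}$$
plus the terms coming from $\kappa_i\Delta\theta^i$ and $\kappa_j\Delta\theta^j$.

After one integration by parts, the latter are bounded by $C\ell_1^{-5}\sum_i\kappa_i\|\nabla\theta^i\|$. The energy inequality $2\kappa_i\int_s^T\|\nabla\theta^i\|^2dt\le1$ shows that their time integral is $O(\ell_1^{-5}\varepsilon^{1/2})$.

In (2.11) we replace every superscript on $\Phi,b,\Sigma$ by $1$. By Proposition 2.5(d), this costs $O(\varepsilon^{1/10})$. After summation over $i,j$, what remains is $\iint\mu\mu\,\mathcal K$, with
$$\tilde b=b^1\circ(\Phi^1)^{-1},\qquad\tilde\Sigma=\Sigma^1\circ(\Phi^1)^{-1}.$$
Proposition 2.5(a) and (b) give the hypotheses of Lemma 2.6 with $r_1=r_0/2$, as soon as $C_0\varepsilon\le\nu\ell_1$. This holds for small $\varepsilon$.

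Now use Lemma 2.6, (2.6), (2.10) and $\ell_1^{2\beta}=\varepsilon^{1/1000}$. We obtain a continuous local martingale $M$, with $M_s=0$, such that
$$0\le e^{-C(t-s)}F_t\le F_s+C\varepsilon^{1/1000}+M_t,\qquad s\le t\le\sigma\wedge T.$$
The right hand side, stopped at $\sigma\wedge T$, is a nonnegative supermartingale. Its maximal inequality gives
$$\mathbb P\Big(\sup_{[s,T]}F>\gamma,\ \sigma>T\Big)\lesssim\gamma^{-1}\big(E[F_s1_{\{\sigma>s\}}]+\varepsilon^{1/1000}\big).$$
Finally, (2.6) and (2.10) give $\|\theta^1-\theta^2\|_{H^{-1}}^2\lesssim F+\varepsilon^{1/1000}$. Since $2\alpha\ge1$, interpolation between $H^{-1}$ and $L^2$ also gives $F_s\lesssim\|\theta^1_s-\theta^2_s\|_{H^{-1}}+\varepsilon^{1/10}$. The claim follows. $\square$

### 2.5 Renormalisation

It remains to prove Lemma 2.4. The main point is that $f_K$ has mean zero, so no counterterm appears in (2.3).

*Proof of Lemma 2.4* The Fourier modes of $X$ have covariance $\hat P(k)e^{-|k|^2|t-t'|}/(2|k|^2)$. Hence
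$$E|X_K(t,x)|^2\lesssim K,\qquad E|\psi_K(t,x)|^2\lesssim K^{-3}.$$

For $k\ne0$, the $k$-th mode of $P\,\mathrm{div}(X\otimes X)$ is centred. By Wick's theorem its covariance at times $r,r'$ is bounded by
$$C|k|^2\sum_{k_1+k_2=k}\frac{e^{-(|k_1|^2+|k_2|^2)|r-r'|}}{|k_1|^2|k_2|^2}\lesssim|k|\,e^{-|k|^2|r-r'|/2}.$$
Here $k_1,k_2\ne0$. We used $|k_1|^2+|k_2|^2\ge|k|^2/2$ and $\sum_{k_1+k_2=k}|k_1|^{-2}|k_2|^{-2}\lesssim|k|^{-1}$, see [ZZ15, Lemma 3.10].

Integrating against the two heat kernels bounds the covariance of the $k$-th mode of $Y$ by $C|k|^{-3}e^{-|k|^2|t-t'|/2}$. Different modes are orthogonal. Therefore $Y_K$ is centred and
$$|E\,Y_K(t,x)\otimes Y_K(t',x)|\lesssim e^{-K^2|t-t'|/2}.$$

The product $\psi_K\cdot\nabla X_{<K}$ is centred because its factors are independent. The expectation of $X_{\le K}\cdot\nabla\psi_K$ is a sum of multiples of $\hat P(k)k$, and these vanish. In Wick's formula for the covariance of either product, $\psi_K(t)$ is therefore paired with a field at time $t'$. This pairing involves only modes with $|k|\ge K$, and it produces a factor $e^{-K^2|t-t'|}$.

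The standard deviations of the two factors are at most $CK^{-3/2}$ and $CK^{3/2}$ in the first product, and $CK^{1/2}$ and $CK^{-1/2}$ in the second. So both covariances are $O(e^{-K^2|t-t'|})$. Estimating the three terms of $f_K$ separately, we find
$$E|\eta_K(t,x)|^2\lesssim\int_0^t\!\!\int_0^te^{-K^{3/2}(2t-r-r')}e^{-K^2|r-r'|/2}\,drdr'\lesssim K^{-7/2}.$$

Let $G$ be one of $K^{-1/2}X_K$, $Y_K$, $K^{3/2}\psi_K$, $K^{7/4}\eta_K$. It lies in a Wiener chaos of order at most two, and $E|G|^2\lesssim1$. Its spectrum and its evolution equation give
$$E|G(t,x)-G(t',x')|^2\lesssim K^4(|t-t'|+|x-x'|).$$
Interpolating between these two bounds, we may raise the right hand side to the power $1/1000$. Gaussian hypercontractivity and Kolmogorov's criterion then give $E\sup_{[0,T]\times\mathbb T^3}|G|\lesssim K^{0.002}$. The definition of $\Gamma$ contains an extra factor $K^{-0.01}$, so the sum over $K$ converges. Only $|m|\le1$ was used. $\square$

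## 3 The limiting flow of kernels

### 3.1 Convergence

*Proof of Theorem 1.1(i) and (ii)* Put
$$\tau_A=\inf\{t\ge s:\ t\ge\tau\ \text{ or }\ \|w(t)\|_{\mathcal C^{1/5}}+\|(X+Y)(t)\|_{H^{-1}}\ge A\},$$
and let $w_A=w1_{\{t<\tau_A\}}$. By Theorem 2.1, $\mathbb P(\tau_A\le T<\tau)\to0$ as $A\to\infty$.

For $\delta\in(0,1)$ define
$$m(k)=\begin{cases}1,&|k|<\delta^{-1/10},\\ \hat\rho(\delta k),&\delta^{-1/10}\le|k|<\delta^{-2},\\0,&|k|\ge\delta^{-2},\end{cases}\qquad h=1_{\{t<\tau_A\}}\big(u_\delta-m(D)(X+Y)\big).$$
The scheme $(\kappa,m,h)$ has velocity $u_\delta$ before $\tau_A$.

Since $|\hat\rho(\delta k)-1|\lesssim\delta|k|$ and $\hat\rho$ decays rapidly, we have $\langle k\rangle^4|\hat\rho(\delta k)-m(k)|\lesssim\delta^{1/2}$. Thus $h$ differs from the mollification of $w_A$ by $O(A\delta^{1/2})$ in $H^3\subset C^1$. It follows that
$$\|h\|_{\mathcal C^{1/5}}\lesssim A,\qquad\|h-w_A\|_\infty\lesssim A\delta^{1/5}.$$
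Two such schemes, possibly with different mollifiers, are therefore $(CA,\varepsilon)$-close with $\varepsilon=\max_i(\kappa_i+\delta_i^{1/10})$.

Let $\theta^1,\theta^2$ be $\mathcal F_s$-measurable with $\|\theta^i\|\le1$. For $\varepsilon$ small, depending on $A$, Proposition 2.7 gives
$$\mathbb P\Big(T<\tau,\ \sup_{t\in[s,T]}\|S^{\kappa_1,\delta_1}_{s,t}\theta^1-S^{\kappa_2,\delta_2}_{s,t}\theta^2\|^2_{H^{-1}}>\gamma\Big)\le\omega(A)+\frac{C_A}\gamma\Big(E\|\theta^1-\theta^2\|_{H^{-1}}+\varepsilon^{1/1000}\Big),\tag{3.1}$$
where $\omega(A)\to0$ as $A\to\infty$. By (2.1), this also holds when some $\delta_i=0$.

Take $\theta^1=\theta^2$, let $\varepsilon\to0$ and then $A\to\infty$. We see that the approximations are Cauchy in probability, and that the limit does not depend on $\rho$. Choose a sequence of parameters along which the convergence is almost sure for all rational $T$ and a countable dense set of data. The operators are contractions, so along this sequence they converge weakly, for all $t\in[s,\tau)$, to contractions $S_{s,t}$.

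Passing to the limit along this sequence shows that (3.1) remains valid with $S_{s,t}$ in place of $S^{\kappa_2,\delta_2}_{s,t}$. Since $\varepsilon^{1/1000}\lesssim(\kappa_1+\delta_1)^{10^{-4}}$ and $2c<10^{-4}$, this proves (i).

Each approximating operator preserves positivity, constants and the integral. These properties pass to weak limits. The Riesz representation theorem, applied on a countable dense subspace of $C(\mathbb T^3)$, then gives the kernels $p_{s,t}$.

Inequality (3.1) has one more consequence. Suppose the $\mathcal F_s$-measurable data $\theta^{\kappa,\delta}$ are uniformly bounded in $L^2$ and converge to $\theta$ in $H^{-1}$ in probability. Then $S^{\kappa,\delta}_{s,t}\theta^{\kappa,\delta}\to S_{s,t}\theta$ in the same sense on $\{t<\tau\}$. Taking $\theta^{\kappa,\delta}=1_{\{s<\tau\}}S^{\kappa,\delta}_{r,s}\theta$ proves the flow property.

Now let $Z_s$ have density $\theta$, let $s=t_0<\dots<t_n$, and let the functions $g_i$ be smooth. On $\{t_n<\tau\}$,
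$$E\Big[\prod_{i=0}^ng_i(Z_{t_i})\,\Big|\,u\Big]=\big\langle g_n,\,S^{\kappa,\delta}_{t_{n-1},t_n}\,g_{n-1}\cdots g_1\,S^{\kappa,\delta}_{t_0,t_1}(g_0\theta)\big\rangle.$$
Multiplication by $g_i$ is continuous on $L^2$ and on $H^{-1}$. By induction, the right hand side converges in probability to the same expression with $S$. This proves (ii). $\square$

### 3.2 Absence of atoms

*Proof of Theorem 1.1(iii)* We are free to choose a convenient scheme. Take diffusivity $\kappa>0$, take $m=1_{\{|k|<1/\kappa\}}$, and let $h$ be the mollification of $w_A$ at scale $\kappa$. Write $\bar S^\kappa$ for its solution operator. By Proposition 2.7 and Section 3.1, $\bar S^\kappa_{s,t}\to S_{s,t}$ in the weak operator topology, in probability, on $\{T<\tau_A\}$ and uniformly in $t\in[s,T]$.

Apply Proposition 2.5 with some $A'\ge A$ and a small absolute $\nu$. Let $\sigma$ be the first time after $s$ at which $\Gamma\ge A'$. Let $Z^1,Z^2$ solve
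$$dZ^i=U(t,Z^i)dt+\sqrt{2\kappa}\,dB^i,\qquad Z^1_s=Z^2_s=x,$$
where $B^1,B^2$ are independent of each other and of $W$. Put $R=\Phi(Z^1)-\Phi(Z^2)$.

By (2.3) and the Itô-Wentzell formula, $R$ has drift
$$b(Z^1)-b(Z^2)+\kappa\big(\Delta\Phi(Z^1)-\Delta\Phi(Z^2)\big).$$
Before $\sigma$, this is $O(B|R|^{1/5}+B\kappa^{0.49})$ by (a) and (c). The quadratic variation of $R$ is $2\mathcal A\,dt$, where
$$\mathcal A=\tfrac12(\Sigma(Z^1)-\Sigma(Z^2))^{\otimes2}+\kappa\sum_{i=1}^2(\nabla\Phi\nabla\Phi^T)(Z^i)\ge\tfrac\kappa2I.$$
Put $\bar\kappa=\kappa/\nu$. By (b), we have $\mathcal A=Q(R)+O(\nu|R|)$ for $\bar\kappa\le|R|\le r_0/2$, with an absolute constant.

Consider $f(r)=(|r|^2+\bar\kappa^2)^{1/4}$, and put $f_1(r)=\frac12(|r|^2+\bar\kappa^2)^{-3/4}$. Then
$$\nabla f=f_1r,\qquad\nabla^2f=f_1\Big(I-\frac32\,\frac{r\otimes r}{|r|^2+\bar\kappa^2}\Big).$$
For $|r|\le\bar\kappa$ the Hessian is at least $f_1I/4$. For every $r$ we have $Q:\nabla^2f\ge\frac52c_0|r|f_1$. For small $\nu$ it follows that
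$$\mathcal A:\nabla^2f(R)\gtrsim(|R|+\kappa)^{-1/2}\qquad\text{when }|R|\le r_0/2.$$

Since $|\nabla f|\lesssim(|r|+\kappa)^{-1/2}$, the drift term is at most half of this lower bound when $|R|\le r_2$ and $\kappa$ is small. Here $r_2>0$ depends only on $A'$. Multiply $f$ by a smooth cutoff which equals one on $|r|\le r_2$. Outside that ball, the drift of the resulting function of $R$ is bounded. Itô's formula and the bi-Lipschitz property of $\Phi$ now give
$$E\int_s^{T\wedge\sigma}(|Z^1_t-Z^2_t|+\kappa)^{-1/2}dt\le C_{A'},\tag{3.2}$$
uniformly in $x$ and in small $\kappa$.

Let $a_k^M=\langle k\rangle^{-5/2}e^{-|k|^2/M^2}$. The standard kernel bound for symbols of order $-5/2$ gives
$$\Big|\sum_ka_k^Me^{ik\cdot r}\Big|\lesssim(|r|+1/M)^{-1/2}.$$
Evaluate this at $r=Z^1_t-Z^2_t$, and average over $B^1,B^2$ and $x$. By (3.2) and Lemma 2.4, for small $\kappa\le1/M$ the variable
$$I_M^\kappa=\int_s^T\sum_ka_k^M\|(\bar S^\kappa_{s,t})^*e^{ik\cdot}\|^2dt$$
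satisfies $\mathbb P(I_M^\kappa>\gamma)\le C/A'+C_{A'}/\gamma$.

The $L^2$ norm is weakly lower semicontinuous. By Fatou's lemma, along an almost surely convergent subsequence, the same tail bound holds on $\{T<\tau_A\}$ with $S$ in place of $\bar S^\kappa$. Let $M$, $\gamma$, $A'$ and $A$ tend to infinity, in this order. We obtain
$$\int_s^T\!\!\int_{\mathbb T^3}\sum_k\langle k\rangle^{-5/2}\Big|\int e^{ik\cdot y}p_{s,t}(x,dy)\Big|^2dxdt<\infty$$
almost surely on $\{T<\tau\}$.

For almost every $(t,x)$, the mean square of the Fourier coefficients of $p_{s,t}(x,\cdot)$ over the cube $[-M,M]^3$ is therefore $O(M^{-1/2})$. By Wiener's lemma this measure has no atoms. $\square$

**Remark 3.1** In [ZZ15] the paracontrolled ansatz is combined with the smoothing of the heat semigroup. Equation (1.1) has no such smoothing. Its role is taken over by the negative term in (2.8), which is produced by the velocity itself. The Wiener chaos argument of [LR02] does not apply directly, because the coefficients $b$ and $\Sigma$ depend on the past of the noise. Lemma 2.6 allows this dependence, since it is a deterministic estimate at a fixed time.

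## 4 Appendix

*Proof of Lemma 2.3* Put $H_r(k)=(2\pi)^{-3}|k|^{-4}\hat P(k)(1-\cos k\cdot r)$. Then
$$(V(x+r)-V(x))^{\otimes2}=2\sum_{|k|\ge K_0}|m(k)|^2H_r(k).$$
The sum of $|H_r|$ over $0<|k|<K_0$ is $O(K_0|r|^2)$, and its sum over $|k|\ge N$ is $O(1/N)$. So it suffices to compare $\sum_{k\ne0}H_r(k)$ with $Q(r):=\int_{\mathbb R^3}H_r(k)\,dk$.

The unit cube centred at the origin contributes $O(|r|^2)$ to the integral. On the other unit cubes we use
$$|\nabla_kH_r(k)|\lesssim|k|^{-5}\min(1,|k|^2|r|^2)+|k|^{-4}|r|\min(1,|k||r|).$$
Summing over the cubes bounds the difference by $C|r|^2\log(2/|r|)\lesssim|r|^{3/2}$.

The matrix $Q$ is homogeneous of degree one and equivariant under orthogonal maps. Hence
$$Q(r)=a_1|r|I+a_2\,\frac{r\otimes r}{|r|}$$
for some constants $a_1,a_2$. Since $\hat P(k)k=0$, it is divergence free, which forces $a_1+3a_2=0$. Its trace is positive. This gives the stated formula with $c_0=-2a_2>0$. $\square$
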